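# Differential operators on direct summands are finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a finitely generated complex algebra that is a direct summand, or more generally a pure subring, of a regular domain. We prove that $\operatorname{gr}D(R)$ is finitely generated, so that $D(R)$ is finitely generated and Noetherian. For rings of invariants this is Schwarz's 1995 conjecture. We identify $\operatorname{gr}D(R)$ with the ring of functions on the cotangent bundle of the smooth locus of $\operatorname{Spec}R$, and show that it has symplectic singularities. We also prove simplicity of $D(R)$ and Bernstein's inequality for the invariants of any representation satisfying an explicit inequality on weights.

## 1. Introduction

Write $D(R)$ for the ring of $\mathbb C$-linear differential operators on $R$, filtered by order. For singular $R$ it need not be finitely generated or Noetherian [BGG]. Invariant rings of reductive groups $G$ have long been expected to behave better.

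* **Schwarz's conjecture** [Sc]. If $V$ is a smooth affine $G$-variety, then $\operatorname{gr}D(\mathcal O(V)^G)$ is finitely generated.
* **The Levasseur–Stafford question** [LS]. If $V$ is a representation of $G$, is $D(\mathcal O(V)^G)$ a simple ring?

Àlvarez Montaner, Huneke and Núñez-Betancourt [AHN] worked around these problems. For any direct summand $R$ of a polynomial ring, they proved that localizations and local cohomology modules have finite length over $D(R)$, and that Bernstein–Sato polynomials exist. Here we treat the ring $D(R)$ itself.

### Previous results

Finite generation was known for finite groups [Ka, Le], for tori [Mu, Sc], for the classical rings of invariants [LS], and for 2-large actions and some further cases [Sc]. For 2-large actions, Fu and Liu [FL1], extending [HSS], recently showed that $\operatorname{gr}D$ is the coordinate ring of a terminal symplectic variety, the affine closure of the cotangent bundle. The 2-large case depends on lifting operators from the quotient to $V$, which is not possible in general.

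Simplicity was known for finite groups [Le], tori [V1], the classical rings of invariants [LS], and certain representations of $SL_2$ [V2]. Hsu [Hs] proved it for the affine closure of $G/[P,P]$, with $P$ a maximal parabolic and $G$ not of type $E$ or $F$. Smith and Van den Bergh [SV] proved the analogue in characteristic $p$. Bernstein's inequality was proved for finite groups in [AHJNTW], and in [Hs] for the varieties considered there.

### New results

Let $R$ be a normal finitely generated domain, and let $U$ be the smooth locus of $\operatorname{Spec}R$. Put
$$\mathcal P(R)=\mathcal O(T^*U).$$
Principal symbols give an inclusion $\operatorname{gr}D(R)\subseteq\mathcal P(R)$.

**Theorem A.** *Let $R$ be a finitely generated $\mathbb C$-algebra which is a pure subalgebra of a regular domain. Then $\operatorname{gr}D(R)=\mathcal P(R)$, and this algebra is finitely generated. Its spectrum has symplectic singularities, with singular locus of codimension at least $4$. In particular, $D(R)$ is finitely generated and left and right Noetherian.*

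This proves Schwarz's conjecture in full. It applies to every $\mathbb C$-subalgebra that is a direct summand of a polynomial ring, since such a subalgebra is automatically finitely generated [Ha].

Say that $R$ has **symplectic type** if $\mathcal P(R)$ is finitely generated and the symplectic form of $T^*U$ is regular on a resolution of $\operatorname{Spec}\mathcal P(R)$. Smooth domains have symplectic type. Theorem A follows from a more general statement.

**Theorem B.**

1. *A finitely generated pure subalgebra of a ring of symplectic type has symplectic type.*
2. *If $R$ has symplectic type, then $\operatorname{gr}D(R)=\mathcal P(R)$, and the singular locus of $\operatorname{Spec}\mathcal P(R)$ has codimension at least $4$.*

For a representation $V$ of $G$ and a one-parameter subgroup $\lambda$, let $w_V(\lambda)$ be the sum of the positive weights of $\lambda$ on $V$, counted with multiplicity.

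**Theorem C.** *Let $V$ be a representation of a reductive group $G$ with Lie algebra $\mathfrak g$. Put $R=\mathcal O(V)^G$ and $d=\dim R$. Suppose that*
$$w_V(\lambda)>w_{\mathfrak g}(\lambda)\quad\text{for every nontrivial }\lambda.\tag{$*$}$$

1. *Both $D(R)$ and the image of $D(\mathcal O(V))^G$ in $D(R)$ are simple rings.*
2. *Every nonzero $D(R)$-module has Gelfand–Kirillov dimension at least $d$. A module has finite length if it has an exhaustive filtration of growth $O(i^d)$ compatible with a standard filtration of $D(R)$.*

Here a standard filtration consists of the powers of a finite-dimensional generating subspace containing $1$.

**Corollary D.** *The ring $D(\mathcal O(V)^G)$ is simple and satisfies Theorem C(2) in each of the following cases.*

1. *$G$ is connected semisimple and $V=\mathfrak g^{\oplus m}$, or $G=PGL_n$ acts on $m$-tuples of $n\times n$ matrices.*
2. *$G=SL_n$ acts on forms of any degree in $n$ variables.*
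3. *$G=SL_2$ and $V$ is arbitrary.*
4. *$G$ is connected semisimple and $\dim V/V^{G_i}\ge N(G)$ for each almost simple factor $G_i$, where $N(G)$ is a suitable constant. For almost simple $G$, this covers all but finitely many $V$ with $V^G=0$.*

We do not settle the Levasseur–Stafford question for all representations that fail $(*)$.

### Method

Composing operators with a splitting is an idea from [Sm] and [AHN]. We apply it to symbols, in order to lift valuations. This shows that the symplectic form has no poles over some finitely generated subalgebra of $\mathcal P(R)$. It follows that $\mathcal P(R)$ is a quotient of a log canonical ring, which is finitely generated by [BCHM]. We then show that the obstructions to lifting symbols to operators are inner Poisson derivations, and vanish. Theorem C comes from applying the decomposition theorem to the bimodule generated by the Reynolds operator.

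## 2. Preliminaries

Let $R$ be a normal finitely generated domain of dimension $d$. Write $X=\operatorname{Spec}R$, $U=X_{\rm reg}$, $T=T^*U$ and $L=\mathbb C(T)$. Let $\omega$ be the symplectic form of $T$ and $\Theta$ the tangent sheaf of $U$. Normality gives $D(R)=\Gamma(U,\mathcal D_U)$ and
$$\mathcal P(R)=\bigoplus_{m\ge0}\mathcal P_m(R),\qquad \mathcal P_m(R)=\Gamma(U,\operatorname{Sym}^m\Theta)=\operatorname{Hom}_R(\operatorname{Sym}^m\Omega_R,R).$$

If $X_f\subseteq U$, then $\mathcal P(R)_f=\mathcal O(T^*X_f)$. Finitely many such sets cover $U$. Hence the normal domain $\mathcal P(R)$ has fraction field $L$. Moreover, for every sufficiently large finitely generated subalgebra $R\subseteq B\subseteq\mathcal P(R)$, the preimage of $U$ in $\operatorname{Spec}B$ is $T$.

Suppose that $\mathcal P(R)$ is finitely generated, with spectrum $Y$. Then $Y\setminus T$ has codimension at least $2$. Indeed, for a prime divisor $E\subseteq Y\setminus T$, some section of $\mathcal O_Y(E)$ would be regular on $T$ but not on $Y$. So $\omega$ extends to a symplectic form on $Y_{\rm reg}$. Thus $R$ has symplectic type exactly when $(Y,\omega)$ has symplectic singularities in Beauville's sense.

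Besides resolution of singularities and standard facts on holonomic $\mathcal D$-modules [HTT], we use three results.

**(F1)** Let $Z$ be smooth, and projective and birational over a normal affine variety $\operatorname{Spec}B$. Let $E$ be a reduced simple normal crossings divisor on $Z$. Then $\bigoplus_{m\ge0}H^0(Z,m(2K_Z+E))$ is a finitely generated $B$-algebra. This is [BCHM, Theorem 1.2] for the klt pair $(Z,\frac12E)$, since every divisor on $Z$ is big over $\operatorname{Spec}B$.

**(F2)** An $n$-dimensional variety with symplectic singularities is rational Gorenstein [Be]. Its singular locus has no component of codimension $3$ [Na]. At a general point of a component of codimension $2$, the variety is analytically $(\mathbb C^2/\Gamma)\times\mathbb C^{n-2}$ with $1\ne\Gamma\subset SL_2$ finite [Re].

**(F3)** If $a:Z\to Z'$ is a projective morphism of smooth varieties, then the right $\mathcal D_{Z'}$-module $\mathcal H^0a_+\Omega_Z^{\rm top}$ is holonomic and semisimple. This is part of the decomposition theorem [BBD, Sa].

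## 3. Finite generation: proof of Theorem B(1)

Let $R\subseteq S$ be pure, with $R$ finitely generated and $S$ of symplectic type. Purity gives $R=S\cap\operatorname{Frac}R$, so $R$ is normal.

Choose a transcendence basis $x_1,\dots,x_d\in R$, with dual fibre coordinates $\xi_1,\dots,\xi_d$. Then $L=\operatorname{Frac}(R)(\xi)$ and $\omega=\sum d\xi_i\wedge dx_i$. The ring $S\otimes_RL$ is a domain with fraction field $L'=\operatorname{Frac}(S)(\xi)$.

Evaluation at the covector $\sum\xi_i\,dx_i$ defines a ring homomorphism $c:\mathcal P(S)\to S\otimes_RL$. For $\tau\in\mathcal P_m(S)$ it is given by
$$c(\tau)=\sum_{i_1,\dots,i_m}\tau(dx_{i_1}\cdots dx_{i_m})\otimes\xi_{i_1}\cdots\xi_{i_m}.$$
This is an $L'$-point of $T^*(\operatorname{Spec}S)_{\rm reg}$ at which the tautological one-form pulls back to $\sum\xi_i\,dx_i$. So the symplectic form $\omega_S$ of that cotangent bundle satisfies
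$$c^*\omega_S=\omega\quad\text{in }\Omega^2_{L'}.\tag{3.1}$$

All valuation rings below contain $\mathbb C$. For a valuation ring $(O,\mathfrak m)$ of $L$, let $O[c]\subseteq L'$ be the $O$-algebra generated by $c(\mathcal P(S))$. If $c_1,\dots,c_n$ are the images of generators of $\mathcal P(S)$, then $O[c]=O[c_1,\dots,c_n]$. Call $O$ **liftable** if $\mathfrak mO[c]\ne O[c]$.

**Lemma 3.1.** *Every valuation ring of $L$ containing $\mathcal P(R)$ is liftable.*

*Proof.* Suppose that $1=\sum a_jc(\tau_j)$ with $a_j\in\mathfrak m$ and $\tau_j\in\mathcal P_{m_j}(S)$. Each $\tau_j$ restricts to an $R$-linear map $\operatorname{Sym}^{m_j}\Omega_R\to S$. Choose a finitely generated $R$-submodule $S_0\subseteq S$ containing $1$ and the images of these maps.

The inclusion $R\subseteq S_0$ is pure with finitely presented cokernel, so it has a retraction $\beta$. Since $L$ is flat over $R$, our equation holds in $S_0\otimes_RL$. Applying $\beta\otimes1$ gives
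$$1=\sum a_j\,(\beta\circ\tau_j),\qquad \beta\circ\tau_j\in\operatorname{Hom}_R(\operatorname{Sym}^{m_j}\Omega_R,R)\subseteq\mathcal P(R)\subseteq O.$$
The right side lies in $\mathfrak m$, a contradiction. ∎

**Lemma 3.2.** *There is a finitely generated subalgebra $B\subseteq\mathcal P(R)$ such that every valuation ring of $L$ containing $B$ is liftable.*

*Proof.* The valuation rings of $L$ form a closed subset of $\{0,1\}^L$, hence a compact space. In it, each set $\{O:b\in O\}$ is open and closed. We claim that the liftable rings form an open set.

Let $W=\operatorname{Spec}L[c_1,\dots,c_n]\subseteq\mathbb A^n_L$. Its closure $\overline W\subseteq\mathbb P^n_L$ defines a point $h:\operatorname{Spec}L\to\mathrm{Hilb}$ of a projective Hilbert scheme. The subschemes that meet $\mathbb A^n$ form an open subset $\mathrm{Hilb}^\circ$, because the universal family is flat and so its projection is an open map.

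For a valuation ring $O$, the point $h$ extends uniquely to $\operatorname{Spec}O$. The resulting family is flat over $O$, so it is the scheme-theoretic closure of $\overline W$. Its intersection with $\mathbb A^n_O$ is therefore $\operatorname{Spec}O[c]$. Thus $O$ is liftable exactly when the closed point of $\operatorname{Spec}O$ maps into $\mathrm{Hilb}^\circ$.

Suppose that this closed point maps into an affine open set $\operatorname{Spec}Q\subseteq\mathrm{Hilb}^\circ$. Then $O$ contains the finitely generated algebra $h^*Q$, and every valuation ring containing $h^*Q$ is liftable. This proves the claim.

By Lemma 3.1, the intersection of the closed sets $\{O:b\in O\}$ over all $b\in\mathcal P(R)$ lies in this open set. By compactness, some finite intersection already does. ∎

**Lemma 3.3.** *Let $O\subseteq O'$ be a local inclusion of discrete valuation rings essentially of finite type over $\mathbb C$. A differential form over $\operatorname{Frac}O$ that is regular over $O'$ is regular over $O$.*

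*Proof.* Let $t$ and $u$ be uniformizers of $O$ and $O'$, with $t=wu^e$, where $w$ is a unit and $e\ge1$. Choose $y_i\in O$ lifting a transcendence basis of the residue field of $O$. Add elements $z_j\in O'$ to obtain lifts of a transcendence basis of the residue field of $O'$. Then $dt,dy_i$ is a basis of $\Omega_O$, and $du,dy_i,dz_j$ is a basis of $\Omega_{O'}$. Since
$$u\,\frac{dt}{t}=e\,du+u\,\frac{dw}{w},$$
the forms $u\,dt/t,\ dy_i,\ dz_j$ also form a basis of $\Omega_{O'}$.

Write the given form as $\frac{dt}{t}\wedge\eta_1+\eta_2$, where $\eta_1$ and $\eta_2$ involve only the $dy_i$. Regularity over $O'$ puts the coefficients of $\eta_1$ in $uO'\cap\operatorname{Frac}O=tO$, and those of $\eta_2$ in $O'\cap\operatorname{Frac}O=O$. ∎

**Proof of Theorem B(1).** Take $B$ as in Lemma 3.2. Enlarge it so that it is normal and $T$ is open in $\operatorname{Spec}B$. Choose a projective resolution $Z\to\operatorname{Spec}B$ that is an isomorphism over $T$, and such that $E=Z\setminus T$ is a simple normal crossings divisor.

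We first show that $\omega$ is regular on $Z$. Let $O$ be the local ring of a prime divisor of $Z$, with uniformizer $t$. It contains $B$, so $t$ is not a unit of $O[c]$. Normalize $O[c]$ and localize at a minimal prime over $t$. This gives a discrete valuation ring $O'$ of $L'$, essentially of finite type over $\mathbb C$, which dominates $O$ and contains $c(\mathcal P(S))$.

Take a resolution of $\operatorname{Spec}\mathcal P(S)$ that is an isomorphism over the smooth locus. The morphism $\operatorname{Spec}O'\to\operatorname{Spec}\mathcal P(S)$ sends the generic point into the smooth locus, so it lifts to this resolution. There $\omega_S$ is regular. By (3.1), $\omega$ is regular over $O'$, and by Lemma 3.3 it is regular over $O$. As $Z$ is smooth, $\omega$ is regular on $Z$.

It follows that $K_Z=\operatorname{div}(\omega^d)$ is effective. It is supported in $E$, because $\omega$ is nondegenerate on $T$. So $F=2K_Z+E$ is effective with support exactly $E$, and
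$$\mathcal P(R)=\mathcal O(Z\setminus E)=\bigcup_{m\ge0}H^0(Z,mF).$$
This union is a homomorphic image of $\bigoplus_mH^0(Z,mF)$, which is finitely generated by (F1). Hence $\mathcal P(R)$ is finitely generated.

We may now take $B=\mathcal P(R)$ in the argument above. It shows that $\omega$ is regular on a resolution of $\operatorname{Spec}\mathcal P(R)$. ∎

## 4. Lifting symbols: proof of Theorem B(2)

Let $R$ have symplectic type. Put $\mathcal P=\mathcal P(R)$ and $Y=\operatorname{Spec}\mathcal P$. Let $p:Y\to X$ be the projection, so that $T=p^{-1}(U)$.

**Lemma 4.1.** *The singular locus of $Y$ has codimension at least $4$. Consequently $H^1(Y_{\rm reg},\mathcal O)=H^2(Y_{\rm reg},\mathcal O)=0$.*

*Proof.* The second statement follows from the first, since $Y$ is affine and Cohen–Macaulay. By (F2), it is enough to exclude a component of the singular locus of codimension $2$.

Such a component would also be a component of $Y\setminus T$. Near a general point of it, take the quotient chart $q:M\to Y$ given by (F2), with $M$ a ball in $\mathbb C^{2d}$. Then $M_0=q^{-1}(Y\setminus T)$ is the fixed locus of $\Gamma$. The form $q^*\omega$ extends across $M_0$ to a $\Gamma$-invariant symplectic form. Hence $M_0$ is a symplectic submanifold of dimension $2d-2$.

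Off $M_0$, the map $\phi=pq$ is a submersion to $U$ with Lagrangian fibres. Choose a holomorphic arc $\gamma$ in $M$ with $\gamma^{-1}(M_0)=\{0\}$. Let $P$ be the irreducible component of
$$\{(m,t):\phi(m)=\phi(\gamma(t))\}$$
that contains the graph of $\gamma$. It has dimension $d+1$. Its fibre $P_0$ over $t=0$ is nonempty, has dimension $d$, and lies in $M_0$.

The fibres over $t\ne0$ are Lagrangian, so $q^*\omega\wedge dt$ vanishes on $P$. At a general point over $P_0$, the normalization of $P$ is smooth and $t=u^e$ for a local coordinate $u$. There $q^*\omega\wedge du=0$, so $q^*\omega$ restricts to zero on $\{u=0\}$. Thus $P_0$ is isotropic of dimension $d$ in a symplectic manifold of dimension $2d-2$. This is impossible. ∎

Put
$$H=H^1(T,\mathcal O)=\bigoplus_{m\ge0}H_m,\qquad H_m=H^1(U,\operatorname{Sym}^m\Theta).$$
For $a\in\mathcal P$, the Hamiltonian vector field $v_a=\{a,\cdot\}$ acts on $H$. If $a\in\mathcal P_m$, it acts with degree $m-1$.

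**Lemma 4.2.** *Let $\delta:\mathcal P\to H$ be a $\mathbb C$-linear derivation such that*
$$\delta\{a,b\}=v_a\delta(b)-v_b\delta(a).\tag{4.1}$$
*Then there is a unique $h\in H$ with $\delta(a)=v_ah$ for all $a$. If $\delta$ is homogeneous of degree $-r\le-2$, then $\delta=0$.*

*Proof.* Let $N=Y_{\rm reg}\setminus T$, which has codimension at least $2$. The sheaves $\mathcal H^i_N(\mathcal O)$ vanish for $i<2$, and $\mathcal M=\mathcal H^2_N(\mathcal O)$ is a holonomic $\mathcal D$-module on $Y_{\rm reg}$. By Lemma 4.1,
$$H\cong H^2_N(Y_{\rm reg},\mathcal O)\cong\Gamma(Y_{\rm reg},\mathcal M).$$
These isomorphisms respect the actions of $\mathcal P$ and of the $v_a$.

The derivation $\delta$ therefore defines an $\mathcal O$-linear map $\Omega^1\to\mathcal M$ on $Y_{\rm reg}$. The symplectic form turns this into an $\mathcal M$-valued one-form $\eta$ with $\eta(v_a)=\delta(a)$. The $v_a$ span the tangent bundle and satisfy $[v_a,v_b]=v_{\{a,b\}}$. So (4.1) says that $\eta$ is closed.

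On an affine open subset of $Y_{\rm reg}$, the $i$th cohomology of the de Rham complex of $\mathcal M$ is
$$\operatorname{Ext}^i_{\mathcal D}(\mathcal O,\mathcal M)=\operatorname{Ext}^i_{\mathcal D}(\mathbb D\mathcal M,\mathcal O)=\operatorname{Ext}^i_{\mathcal D}(\mathbb D\mathcal M,R\Gamma_N\mathcal O).$$
The first equality is holonomic duality. The second holds because the dual $\mathbb D\mathcal M$ is supported on $N$. The last group vanishes for $i<2$, since $R\Gamma_N\mathcal O$ has no cohomology in degrees below $2$. So $\eta$ has a unique primitive on each affine open set. These primitives glue to the required $h$.

If $\delta$ has degree $-r$, uniqueness forces $h\in H_{1-r}$. This space is zero for $r\ge2$. ∎

**Proof of Theorem B(2).** It remains to lift symbols. Let $\mathcal D^m$ be the sheaf of operators of order at most $m$ on $U$, with $\mathcal D^m=0$ for $m<0$. We prove the following statement by induction on $r\ge1$:

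> $(L_r)$ For every $m$, each $\sigma\in\mathcal P_m$ lifts to $\Gamma(U,\mathcal D^m/\mathcal D^{m-r})$.

The case $r=1$ is trivial, and the case $r=m+1$ lifts $\sigma$ to $D(R)$.

Assume $(L_r)$. On a finite affine cover of $U$, represent a lift of $\sigma$ by operators $P_i$ of order at most $m$ with $P_j-P_i\in\mathcal D^{m-r}$. The symbols of these differences define a class $\delta(\sigma)\in H_{m-r}$. It is the obstruction to lifting one step further, so it suffices to prove that $\delta=0$.

*The class does not depend on the lift.* Two lifts differ by a section of $\mathcal D^k/\mathcal D^{m-r}$ with $k\le m-1$. By $(L_r)$, the symbol of such a section lifts modulo $\mathcal D^{k-r}\subseteq\mathcal D^{m-r-1}$. Subtract this lift and use induction on $k$. This shows that the section itself lifts modulo $\mathcal D^{m-r-1}$, so its obstruction is zero.

*The case $r\ge2$.* Let the operators $Q_i$ represent a lift of a second symbol. We have
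$$P_jQ_j-P_iQ_i=(P_j-P_i)Q_j+P_i(Q_j-Q_i),$$
$$[P_j,Q_j]-[P_i,Q_i]=[P_j-P_i,Q_j]+[P_i,Q_j-Q_i].$$
Taking symbols shows that $\delta$ is a derivation satisfying (4.1). It has degree $-r$, so it vanishes by Lemma 4.2.

*The case $r=1$.* Choose the cover so that its members carry volume forms $\nu_i$, with $\nu_j=g_{ij}\nu_i$. Let $*_i$ denote the formal adjoint with respect to $\nu_i$. By averaging, choose the $P_i$ so that $P_i^{*_i}=(-1)^mP_i$.

Put $g=g_{ij}$ and $Q=P_j-P_i$. Since $P^{*_i}=gP^{*_j}g^{-1}$ for every operator $P$,
$$Q^{*_i}=(-1)^m\bigl(Q-[P_j,g]g^{-1}\bigr).$$
On the other hand, $Q^{*_i}\equiv(-1)^{m-1}Q$ modulo $\mathcal D^{m-2}$. Hence $\delta(\sigma)$ is represented by the cocycle $\frac12v_\sigma(g_{ij})/g_{ij}$.

Up to a constant, this is the contraction of $v_\sigma$ with the Atiyah class of the line bundle $p^*\Omega^d_U$ on $T$. Both the line bundle and the vector field extend to the smooth variety $Y_{\rm reg}$. So $\delta(\sigma)$ is restricted from $H^1(Y_{\rm reg},\mathcal O)=0$. ∎

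**Proof of Theorem A.** Let $R$ be pure in a regular domain $S$. By Popescu's theorem [Po], $S$ is a filtered colimit of smooth $\mathbb C$-algebras. The map $R\to S$ factors through one of them, say $S'$. After passing to a connected component, we may assume that $S'$ is a domain. The map $R\to S'$ is pure because its composite with $S'\to S$ is pure. Now apply both parts of Theorem B. Finite generation and the Noetherian properties pass from $\operatorname{gr}D(R)$ to $D(R)$. ∎

## 5. Simplicity: proof of Theorem C(1)

Let $S=\mathcal O(V)$ and $R=S^G$, and let $\mathcal W=D(S)$ be the Weyl algebra. Choose a maximal compact subgroup $K\subseteq G$ and a $K$-invariant Hermitian norm on $V$. The Reynolds operator $\beta\in\operatorname{End}_{\mathbb C}(S)$ is
$$(\beta\varphi)(v)=\int_K\varphi(kv)\,dk.$$

**Proposition 5.1.** *If $(*)$ holds, then the $\mathcal W$-bimodule $\mathcal N=\mathcal W\beta\mathcal W\subseteq\operatorname{End}_{\mathbb C}(S)$ is holonomic and semisimple.*

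The proof uses the link between square-integrable forms and intersection cohomology $\mathcal D$-modules, as in [Vi]. Inequalities similar to $(*)$ govern temperedness in [BK].

*Proof.* Regard a bimodule as a right $\mathcal D_{V\times V}$-module by the rule $F\cdot(P\otimes Q)=P^tFQ$. Here $t$ is the anti-involution that fixes the coordinates and sends $\partial_i$ to $-\partial_i$. Consider
$$a:Z=G\times V\longrightarrow V\times V,\qquad a(g,v)=(v,gv).$$
Let $\nu=dg\wedge dv$, where $dg$ is a left-invariant algebraic volume form on $G$. Embed $Z$ as a dense open subset of a smooth variety $\overline Z$ on which $a$ extends to a projective morphism $\overline a$.

*Step 1: $\nu$ is regular on $\overline Z$.* A rational top form that is locally square-integrable is regular. So it suffices to prove that, for each $\rho>0$, the function
$$g\longmapsto\operatorname{vol}\{v:|v|\le\rho,\ |gv|\le\rho\}$$
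is integrable for Haar measure on $G$.

Use the Cartan decomposition $G=K\exp(\mathfrak a^+)K$. Here $\mathfrak a$ is the real span of the cocharacters of a maximal torus, and $\mathfrak a^+$ is the closed positive chamber. At $x\in\mathfrak a^+$, the Haar density is a constant times
$$\prod_{\alpha>0}\sinh^2\alpha(x)\le e^{2w_{\mathfrak g}(x)}.$$
An orthonormal basis of weight vectors shows that the volume above is at most a constant times $e^{-2w_V(x)}$.

The function $w_V-w_{\mathfrak g}$ is linear on the cones of a rational fan. So $(*)$ gives $w_V(x)-w_{\mathfrak g}(x)\ge\epsilon|x|$ for some $\epsilon>0$, and the integral converges.

*Step 2: $\nu$ generates a semisimple module.* Since $Z$ is affine, the module of sections of $\mathcal H^0a_+\Omega^{\rm top}_Z$ is
$$M=\Omega^{\rm top}(Z)\otimes_{\mathcal D(Z)}\bigl(\mathcal O(Z)\otimes_{S\otimes S}(\mathcal W\otimes\mathcal W)\bigr).$$
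By Step 1, the element $\nu\otimes1$ lies in the image of the restriction map from $\mathcal H^0\overline a_+\Omega^{\rm top}_{\overline Z}$. By (F3), it generates a holonomic semisimple submodule of $M$.

*Step 3: there is a homomorphism $M\to\operatorname{End}_{\mathbb C}(S)$ sending $\nu\otimes1$ to $\beta$.* For $u\in\mathcal O(Z)$, define $I_u\in\operatorname{End}_{\mathbb C}(S)$ by
$$(I_u\varphi)(v)=\int_Ku(k,v)\,\varphi(kv)\,dk.$$
Then $I_1=\beta$ and $I_{u\,a^*(s_1\otimes s_2)}=s_1I_us_2$. So the rule $u\nu\otimes(P\otimes Q)\mapsto P^tI_uQ$ defines a homomorphism on $\Omega^{\rm top}(Z)\otimes_{S\otimes S}(\mathcal W\otimes\mathcal W)$.

The ring $\mathcal D(Z)$ is generated by $\mathcal O(Z)$, the coordinate vector fields on $V$, and the right-invariant vector fields given by $\operatorname{Lie}K$. Each of these fields $\zeta$ preserves $\nu$, so $(u\nu)\cdot\zeta=-\zeta(u)\nu$. Let $x_i$ and $y_j$ be the coordinates of $v$ and $gv$. Our homomorphism factors through $M$ provided that
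$$I_{\zeta(u)}+\sum_jI_{u\zeta(y_j)}\,\partial_j=\sum_i\partial_i\,I_{u\zeta(x_i)}$$
for all these $\zeta$ and all $u$.

Applied to $\varphi$, the left side is the integral over $K$ of $\zeta(u\cdot\varphi(gv))$. If $\zeta=\partial_i$, the identity is differentiation under the integral sign. If $\zeta$ comes from $\operatorname{Lie}K$, the right side is zero, and so is the left side by invariance of $dk$.

Thus $\mathcal N$ is a quotient of the semisimple module of Step 2. ∎

**Proof of Theorem C(1).** Let $A_0$ be the image of $\mathcal W^G$ in $D(R)$. For $P\in\mathcal W$, put $\overline P=\beta P|_R$. This is the restriction of the $K$-average of $P$, so it lies in $A_0$.

Let $0\ne h\in R$. If $n$ exceeds the order of $P$, then $h^nP\in\mathcal Wh$. Hence every element of $\mathcal N/\mathcal Wh\beta\mathcal W$ is killed on the left by a power of $h$. By Proposition 5.1, this quotient embeds in $\mathcal N$. But left multiplication by $h$ is injective on $\operatorname{End}_{\mathbb C}(S)$, so the quotient is zero.

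We can therefore write $\beta=\sum P_jh\beta Q_j$. Composing with $\beta$ on the left and restricting to $R$ gives
$$1=\sum\overline P_j\,h\,\overline Q_j.$$
Every nonzero ideal of $A_0$ or of $D(R)$ contains a nonzero element $h\in R$, obtained by taking repeated commutators with elements of $R$. So both rings are simple. ∎

## 6. Bernstein's inequality: proof of Theorem C(2)

We follow Joseph's argument, in the form developed by Bavula and used in [AHJNTW]. By Theorem A, $D(R)$ has a finite-dimensional generating subspace $B$ containing $1$. We claim that there is a constant $C$ such that
$$1\in B^{Ci}\,P\,B^{Ci}\qquad\text{for all }i\ge1\text{ and }0\ne P\in B^i.\tag{6.1}$$
Say that an element is *reached* if it lies in $B^{O(i)}PB^{O(i)}$, with constants independent of $P$ and $i$. Elements of $R$ of degree $O(i)$ lie in $B^{O(i)}$.

The operator $P$ has order $O(i)$. After $O(i)$ commutators with generators of $R$, we reach a nonzero $h\in R$. It has degree $O(i)$, because the elements of $B$ raise degrees by a bounded amount.

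Choose a homogeneous Noether normalization $R_0=\mathbb C[x_1,\dots,x_d]\subseteq R$. The ring $R$ is Cohen–Macaulay, hence free over $R_0$. The determinant of multiplication by $h$ is a nonzero element of $R_0\cap hR$ of degree $O(i)$. So it is reached.

Fix $0\ne f\in R_0$ such that the derivations $\theta_j=f\,\partial/\partial x_j$ preserve $R$. For $g\in R_0$,
$$[\theta_j,f^kg]-k\frac{\partial f}{\partial x_j}f^kg=f^{k+1}\frac{\partial g}{\partial x_j}.$$
Applying this identity $O(i)$ times, we reach $f^n$ for some $n=O(i)$.

Since $\mathcal N$ is holonomic and has no $f$-torsion, the section $\beta$ satisfies a Bernstein–Sato equation
$$b(s)f^s\beta=\sum_jP_j(s)f^{s+1}\beta Q_j\qquad(s\in\mathbb N),$$
with $0\ne b\in\mathbb C[s]$, $P_j\in\mathcal W[s]$ and $Q_j\in\mathcal W$. Composing with $\beta$ and restricting to $R$ gives
$$b(s)f^s=\sum_j\overline{P_j(s)}\,f^{s+1}\,\overline Q_j.$$
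The operators $\overline{P_j(s)}$ and $\overline Q_j$ lie in a fixed power of $B$. Fix $s_0\in\mathbb N$ larger than every integer root of $b$. From $f^n$ we then reach $f^{s_0}$ in $O(i)$ steps. This fixed element generates the unit ideal by Theorem C(1). This proves (6.1).

Let $m$ be a nonzero element of a $D(R)$-module. By (6.1), the map
$$B^i\longrightarrow\operatorname{Hom}_{\mathbb C}(B^{Ci}m,\ B^{(C+1)i}m)$$
is injective. The ordered monomials in the $x_j$ and $\theta_j$ are linearly independent, so $\dim B^i$ is at least a constant times $i^{2d}$. Hence $\dim B^im\ge\epsilon i^d$, with $\epsilon>0$ independent of the module and of $m$. This is Bernstein's inequality.

Finally, suppose that a module has a compatible exhaustive filtration with $\dim F_i\le C'i^d$ for large $i$. A chain of submodules with $\ell$ nonzero successive quotients gives $\dim F_{i+i_0}\ge\ell\epsilon i^d$ for some $i_0$ and all $i$. So $\ell\le C'/\epsilon$. ∎

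## 7. Proof of Corollary D

For semisimple $G$, the weights $\chi$ of any representation sum to zero. Hence $2w_V(\lambda)=\sum_\chi|\chi(\lambda)|$. When $R$ is a polynomial ring, $D(R)$ is a Weyl algebra and the conclusions are classical. We verify $(*)$ in all other cases.

**(1)** For $m=1$ the invariant ring is polynomial. For $m\ge2$ we have $w_V\ge2w_{\mathfrak g}$, and $w_{\mathfrak g}(\lambda)>0$ for nontrivial $\lambda$.

**(2)** For forms of degree $e\le2$ the invariant ring is polynomial. Let $e\ge3$ and $\lambda=(\lambda_1,\dots,\lambda_n)\neq 0$ with $\sum\lambda_i=0$. Let $\mu$ run over the exponent vectors of degree $e$. By symmetry,
$$\sum_\mu\mu_i\langle\mu,\lambda\rangle=c\lambda_i,\qquad c=\sum_\mu(\mu_1^2-\mu_1\mu_2)=\binom{n+e}{n+1}.$$
The last sum is the coefficient of $t^e$ in $t/(1-t)^{n+2}$. Taking absolute values and summing over $i$ gives
$$2w_V(\lambda)\ge\frac ce\sum_i|\lambda_i|\ge\frac{(n+2)(n+3)}6\sum_i|\lambda_i|.$$
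On the other hand,
$$2w_{\mathfrak g}(\lambda)=\sum_{i\ne j}|\lambda_i-\lambda_j|\le2(n-1)\sum_i|\lambda_i|.$$
So $(*)$ follows from $(n+2)(n+3)-12(n-1)=n^2-7n+18>0$.

**(3)** For $\lambda(t)=\operatorname{diag}(t,t^{-1})$, the condition is $w_V(\lambda)>2$. It fails only when the nontrivial part of $V$ is $0$, $\mathbb C^2$, $\mathbb C^2\oplus\mathbb C^2$ or $\mathfrak{sl}_2$. In these cases the invariant ring is polynomial.

**(4)** Fix an inner product invariant under the Weyl group. Write $\chi_i$ and $\lambda_i$ for the components belonging to $G_i$. By Schur orthogonality, the average of $\chi(w\lambda)^2$ over the Weyl group is
$$\sum_i\frac{|\chi_i|^2|\lambda_i|^2}{\operatorname{rank}G_i}.$$
The weights of $V$ are permuted by the Weyl group, and nonzero weights have norm bounded below. It follows that $w_V(\lambda)\ge c\,\max_in_i|\lambda_i|$. Here $c>0$ depends only on $G$, and $n_i$ counts the weights with $\chi_i\ne0$, with multiplicity.

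The simple root vectors of $G_i$ embed the zero weight space of $V/V^{G_i}$ into the sum of its nonzero weight spaces. Hence $n_i\ge\frac12\dim V/V^{G_i}$. Since $w_{\mathfrak g}(\lambda)$ is at most a constant times $\max_i|\lambda_i|$, condition $(*)$ holds once all these dimensions are large. ∎
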